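\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\def\Ga{\Gamma}
\def\ga{\gamma}
\def\ka{\kappa}
\def\H{\mathcal H}
\def\RRR{\mathbf R}
\def\ZZ{\mathbf Z}
\def\HS{\mathrm{HS}}
\newcommand{\bpr}{\noindent\textbf{Proof}: ~}
\newcommand{\epr}{~$\blacksquare$\medskip}

\title{Super-rigidity of irreducible affine isometric actions on Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Ga$ be an irreducible lattice in a product $G$ of at least two isotropic simple algebraic groups over local fields. Bekka, Pillon and Valette proved that an irreducible affine isometric action of $\Ga$ extends to $G$ when its linear part does not weakly contain the trivial representation. We remove this assumption. More generally, let $\Ga$ be any lattice in a compactly generated group $G=G_1\times G_2$ such that the action of each factor on $G/\Ga$ is weakly mixing and has a spectral gap. We show that every affine isometric action of $\Ga$ has an invariant affine subspace on which it extends to $G$. The main step is that every unitary representation of $\Ga$ is the direct sum of one that extends to $G$ and one with a uniform spectral gap. As applications, irreducible lattices in products of centre-free simple groups have properties $(\tau)$ and (T;FD) and are character rigid. In the case of Lie groups they have property FW, as conjectured by Cornulier.
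\end{abstract}

\section{Introduction}

Irreducible lattices in products of rank one groups do not have property (T), but they share many rigidity properties with groups that do. Since the work of Margulis \cite{Mar} and Shalom \cite{Sha}, one has been led to expect that the failure of property (T) is entirely due to the ambient group. This paper makes that expectation precise, both for unitary representations and for affine isometric actions on Hilbert spaces.

Following Neretin \cite{Ner}, an affine isometric action is called \emph{irreducible} if the whole space is its only non-empty closed invariant affine subspace. Let $\Ga$ be a lattice in a product $G$ of compactly generated groups, with dense projections to the factors, and suppose that $\Ga$ is co-compact or that the factors are isotropic simple algebraic groups. Bekka, Pillon and Valette \cite[Theorem 6.4]{BPV} proved that an irreducible action of $\Ga$ extends to $G$, \emph{provided that its linear part does not weakly contain the trivial representation}. The proviso comes from Shalom's super-rigidity theorem, which is about reduced cohomology. The following example shows what it leaves out.

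\begin{Ex}\label{guichardet}\rm
Let $\pi$ be a non-trivial irreducible unitary representation of a countable group, and suppose that $\pi$ almost has invariant vectors. By \cite{Gui}, some cocycle is a limit of coboundaries without being a coboundary. The associated affine action is irreducible \cite[Example 1.3]{BPV}, although its class in reduced cohomology is zero.
\end{Ex}

To remove the proviso one must therefore control the unitary representations of $\Ga$ close to the trivial one. We do so under a condition that involves only the lattice.

\begin{Def}\rm
Let $G_1,G_2$ be second countable, compactly generated, locally compact groups. A lattice $\Ga$ in $G=G_1\times G_2$ \emph{satisfies (SG)} if, for $i=1,2$, the representation of $G_i$ on $L^2_0(G/\Ga)$ does not weakly contain the trivial representation and has no non-zero finite-dimensional sub-representation.
\end{Def}

Irreducible lattices in products of centre-free simple groups over local fields satisfy (SG); see Subsection \ref{alg}. In the two columns below we set a Kazhdan group (left) against a lattice satisfying (SG) (right). The right column is our main result. It needs no co-compactness or integrability assumption on $\Ga$.

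\begin{enumerate}
\item Unitary representations

\begin{tabular}{c|c}
\begin{minipage}{58mm}
Every representation is the sum of a trivial one and one with a uniform spectral gap.
\end{minipage}&
\begin{minipage}{62mm}
Every representation is the sum of one that extends to $G$ and one with a uniform spectral gap (Theorem \ref{unitary}).
\end{minipage}
\end{tabular}

\item Affine isometric actions

\begin{tabular}{c|c}
\begin{minipage}{58mm}
Every action has a fixed point.
\end{minipage}&
\begin{minipage}{62mm}
Every action extends to $G$ on some closed invariant affine subspace (Theorem \ref{affine}).
\end{minipage}
\end{tabular}

\item Irreducible affine actions

\begin{tabular}{c|c}
\begin{minipage}{58mm}
There are none in positive dimension.
\end{minipage}&
\begin{minipage}{62mm}
They are exactly the restrictions of the irreducible actions of $G$ (Corollary \ref{irred}).
\end{minipage}
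\end{tabular}
\end{enumerate}

For irreducible lattices in products of centre-free simple algebraic groups, this has the following consequences.
\begin{itemize}
\item The super-rigidity theorem of \cite{BPV} holds with no assumption on the linear part (Theorem \ref{superrig}). Corollary \ref{general} extends this to all the algebraic groups considered in \cite{BPV}.
\item The situation of Example \ref{guichardet} never occurs (Corollary \ref{WIE}). Marrakchi \cite{Mrr} records the question whether a finitely generated group with this property must be virtually nilpotent or Kazhdan. The answer is no.
\item The lattice has the properties $(\tau)$ and (T;FD) of Lubotzky and Zimmer \cite{LZ}, and it is character rigid (Corollaries \ref{finite} and \ref{char}). Character rigidity was known in the presence of a Kazhdan factor \cite{BBHP} and for non-uniform lattices in Lie groups \cite{DGGHL}.
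\item When $G$ is a Lie group, the lattice has property FW (Corollary \ref{FW}). This was conjectured by Cornulier \cite{Cor}; see \cite{CM} for recent partial results.
\end{itemize}
To our knowledge, all of these were open for co-compact irreducible lattices in $PSL_2(\RRR)\times PSL_2(\RRR)$.

The closest earlier results on affine actions are those of \cite{Sha,BPV}; irreducible actions were studied further in \cite{Bek17,Mrr}. Spectral gap theorems for products were obtained by Bader, Gelander and Levit \cite{BGL}, and by Machado and Yifrach \cite{MY}, who proved the Stuck--Zimmer conjecture for lattices in Lie groups. Those theorems concern Koopman representations and use the stabilizers of the action, whereas ours applies to every unitary representation. The new ingredient here is Proposition \ref{key}. Two of the ideas in its proof have ancestors. Passing from a vector-valued automorphic function to its pointwise inner products, and then using positivity, is in the spirit of the Rankin--Selberg method. Using a spectral gap for the tensor square on one of two commuting groups goes back to Popa \cite{Pop}. Other borrowed arguments are credited where they occur.

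The paper is arranged as follows. Section 2 fixes notations and draws two consequences of (SG). Section 3 contains the main estimate, and Section 4 the super-rigidity theorems. The applications are in Section 5. For co-compact lattices not satisfying (SG) we do not improve on \cite{BPV}, and Section 6 shows that in that generality the assumption on the linear part cannot be dropped.

\section{Lattices in products}

\subsection{Notations}

Hilbert spaces are complex and separable, and representations and actions are continuous. An affine isometric action is written $\alpha(g)v=\pi(g)v+b(g)$, and $\partial_v(g)=\pi(g)v-v$. Projecting $b$ onto a closed $\pi$-invariant subspace defines the \emph{projected action} on that subspace. We use four results of \cite{BPV}, numbered as in the arXiv version of November 2014.
\begin{enumerate}
\item[(B1)] (Proposition 2.1.) If $\alpha$ is irreducible, no projected action on a non-zero subspace has a fixed point.
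\item[(B2)] (Theorem 4.1.) An irreducible action stays irreducible on a lattice, provided that $\|b(\cdot)\|$ is integrable on some fundamental domain.
\item[(B3)] (Proposition 4.4.) In an irreducible action, the centre acts by translations.
\item[(B4)] (Proposition 6.1.) Let $\alpha$ be an action of a product of compactly generated groups $G_1,\dots,G_n$, whose linear part does not weakly contain the trivial representation. Then $\alpha$ is irreducible if and only if it is conjugate to a sum $\bigoplus_i\alpha_i$ of irreducible actions, with $\alpha_i$ factoring through $G_i$.
\end{enumerate}

\emph{Until the end of Section 4, $\Ga$ is a lattice in $G=G_1\times G_2$ satisfying (SG).} The group $G$ is unimodular, and we normalize its Haar measure so that the induced measure $m$ on $X=G/\Ga$ has mass $1$. Let $\ka$ be the representation of $G$ on $L^2(X)$, and $\ka_0$ its restriction to the space $L^2_0(X)$ of functions with mean zero.

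Choose a compact symmetric generating neighbourhood $S_i$ of the identity in $G_i$. Let $\ell$ be the word length on $G$ with respect to $S=S_1\times S_2$. Let $\mu_i$ be an even convolution power of the normalized Haar measure on $S_i^2$, and set $\mu=\mu_1\otimes\mu_2$. Each $\mu_i$ is symmetric and compactly supported, has a continuous density which is positive on $S_i^2$, and acts as a positive contraction in every unitary representation.

There is a constant $C_0$ such that, for every unitary representation $\sigma$ of $G$ and every vector $\eta$,
\begin{equation}\label{energy}
\|\sigma(g)\eta-\eta\|^2\leq C_0\,\ell(g)^2\,\langle(1-\sigma(\mu))\eta|\eta\rangle\qquad(g\in G).
\end{equation}
Indeed, it is enough to consider $g\in S$. One then averages over $t\in S$ the inequality
$$\|\sigma(g)\eta-\eta\|^2\leq2\|\sigma(gt)\eta-\eta\|^2+2\|\sigma(t)\eta-\eta\|^2,$$
and uses $\int\|\sigma(h)\eta-\eta\|^2d\mu(h)=2\langle(1-\sigma(\mu))\eta|\eta\rangle$. The same estimate holds for $(G_i,\mu_i)$, so (SG) gives $\|\ka_0(\mu_i)\|<1$. Taking higher convolution powers, we assume from now on that
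\begin{equation}\label{gap}
\|\ka_0(\mu_i)\|\leq\tfrac18\qquad(i=1,2).
\end{equation}

\subsection{Two consequences of the spectral gap}

\begin{Lem}\label{stable}
We have $\|(\ka_0\otimes\ka_0)(\mu_1)\|\leq\frac18$.
\end{Lem}

\bpr Since $\ka_0|_{G_2}$ has no finite-dimensional sub-representation, there is a sequence $h_k\in G_2$ with $\ka_0(h_k)\to0$ weakly \cite{BR}. Let $\xi=\sum_ja_j\otimes b_j$ be a finite sum, where $a_j,b_j$ are bounded functions of mean zero. Set $\xi_k=\sum_ja_j\cdot\ka(h_k)b_j\in L^2(X)$. Then $\int\xi_k\,dm\to0$. For $g\in G_1$, which commutes with $h_k$, we have
$$\langle\ka(g)\xi_k|\xi_k\rangle=\sum_{j,l}\int_X(\ka(g)a_j)\overline{a_l}\cdot\ka(h_k)\big((\ka(g)b_j)\overline{b_l}\big)\,dm\ \longrightarrow\ \langle(\ka_0\otimes\ka_0)(g)\xi|\xi\rangle.$$
By (\ref{gap}), $\langle\ka(\mu_1)\xi_k|\xi_k\rangle\leq\frac18\|\xi_k\|^2+|\int\xi_k\,dm|^2$. Dominated convergence gives $\langle(\ka_0\otimes\ka_0)(\mu_1)\xi|\xi\rangle\leq\frac18\|\xi\|^2$. The lemma follows, as the operator is positive and such vectors $\xi$ are dense.\epr

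For $x\in X$, set $d(x)=\min\{\ell(g):g\Ga=x\}$. Choose a Borel fundamental domain $\Omega$ for the right action of $\Ga$, such that $\ell(\omega)=d(\omega\Ga)$ for $\omega\in\Omega$. Define $c:G\to\Ga$ by $g\in\Omega c(g)$. Then $c(g\ga)=c(g)\ga$ and $\ell(c(g))\leq2\ell(g)$. The set $\Omega\cap S$ has positive measure, since it maps onto $\{d\leq1\}$.

\begin{Lem}\label{tails}
We have $\int_\Omega\ell(\omega)^2\,d\omega<\infty$.
\end{Lem}

\bpr Let $r$ be such that $\mu$ is supported in $S^r$. Set $B=\{d\leq1\}$ and $A_k=\{d>rk+1\}$. The function $\ka(\mu)^k1_B$ vanishes on $A_k$, so by (\ref{gap})
$$0=\langle\ka(\mu)^k1_B|1_{A_k}\rangle\geq m(B)m(A_k)-8^{-k}\sqrt{m(B)m(A_k)}.$$
Hence $m(A_k)\leq64^{-k}/m(B)$.\epr

\subsection{Induced representations}

Let $(\pi,\H)$ be a unitary representation of $\Ga$. Let $V$ be the Hilbert space of measurable maps $f:G\to\H$ such that $f(g\ga)=\pi(\ga)^{-1}f(g)$ and $\|f\|^2=\int_\Omega\|f(\omega)\|^2d\omega<\infty$. The induced representation $\Pi$ acts on $V$ by $(\Pi(h)f)(g)=f(h^{-1}g)$. For $f,f'\in V$, define functions on $X$ by
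$$[f,f'](g\Ga)=\langle f(g)|f'(g)\rangle,\qquad|f|=[f,f]^{1/2},$$
and write $\|f\|_4$ for the $L^4$-norm of $|f|$. The bracket is a continuous sesquilinear map $V\times V\to L^1(X)$. It satisfies
$$\int_X[f,f']\,dm=\langle f|f'\rangle,\qquad[\Pi(g)f,\Pi(g)f']=\ka(g)[f,f'].$$

Set $P_i=\Pi(\mu_i)$ and $P=P_1P_2=\Pi(\mu)$. By Jensen's inequality we have, almost everywhere,
\begin{equation}\label{jensen}
|P_if|\leq\ka(\mu_i)|f|,\qquad|P_if|^2\leq\ka(\mu_i)|f|^2.
\end{equation}
Let $E_i\subset V$ be the spectral subspace of $P_i$ for the interval $[\frac12,1]$. The restriction of $P_i$ to $E_i$ has an inverse $P_i^{-1}$ of norm at most $2$. Since the factors commute, \emph{$E_1$ is $G_2$-invariant and $E_2$ is $G_1$-invariant}.

For $\xi\in\H$, define $f_\xi\in V$ by $f_\xi(g)=\pi(c(g))^{-1}\xi$; thus $f_\xi=\xi$ on $\Omega$. Let $\nu$ be the probability measure on $\Ga$ which is the image of $d\mu(h)\,d\omega$ under $(h,\omega)\mapsto c(h^{-1}\omega)$. It does not depend on $\pi$, and $\sum_\ga\nu(\ga)\ell(\ga)^2<\infty$ by Lemma \ref{tails}. We have
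\begin{equation}\label{D}
D(\xi):=\sum_{\ga\in\Ga}\nu(\ga)\|\pi(\ga)\xi-\xi\|^2=\int_G\|\Pi(h)f_\xi-f_\xi\|^2d\mu(h)=2\langle(1-P)f_\xi|f_\xi\rangle.
\end{equation}

\section{Use of Gram matrices}

The aim of this section is to prove that the pointwise inner product of a vector of $E_1$ with a vector of $E_2$ is constant on $X$.

\subsection{A dimension-free estimate}

\begin{Lem}\label{L4}
For $f\in E_i$, we have $\|f\|_4^2\leq20\|f\|^2$.
\end{Lem}

\bpr Assume $\|f\|=1$. For $k\geq0$, the function $s_k=|P_i^{-k}f|$ has $L^2$-norm at most $2^k$. By (\ref{jensen}) and (\ref{gap}),
$$|f|\leq\ka(\mu_i)^ks_k=\int_Xs_k\,dm+r_k,\qquad\text{where}\quad\|r_k\|_2\leq8^{-k}2^k=4^{-k}.$$
As $\int s_k\,dm\leq2^k$, we get $m(|f|>2^{k+1})\leq m(r_k>2^k)\leq64^{-k}$. Therefore
$$\int_X|f|^4dm\leq2^4+\sum_{k\geq0}2^{4(k+2)}64^{-k}<400.$$
This proves the lemma.\epr

For a family $\mathbf f=(f_1,\dots,f_N)$ in $E_i$, consider the field of positive matrices $Q_{\mathbf f}(x)=([f_j,f_l](x))_{j,l}$. Its mean is the Gram matrix $\overline Q_{\mathbf f}=(\langle f_j|f_l\rangle)_{j,l}$. For a field of matrices $Q$, we write $\|Q\|_2^2=\int_X\|Q(x)\|_{\HS}^2\,dm(x)$, where $\HS$ refers to the Hilbert--Schmidt norm.

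\begin{Prop}\label{gram}
For every finite family $\mathbf f$ in $E_i$, we have $\|Q_{\mathbf f}\|_2\leq8\|\overline Q_{\mathbf f}\|_{\HS}$. In particular, $\|f\|_4^2\leq8\|f\|^2$ for $f\in E_i$.
\end{Prop}

\bpr Let $c_N$ be the best constant for families of $N$ vectors. It is finite, because Lemma \ref{L4} gives
$$\|Q_{\mathbf f}\|_2\leq\sum_j\|f_j\|_4^2\leq20\sqrt N\,\|\overline Q_{\mathbf f}\|_{\HS}.$$
Set $f_j'=P_i^{-1}f_j\in E_i$. Apply the second inequality of (\ref{jensen}) to a countable dense set of linear combinations of the $f'_j$. This gives the matrix inequality
$$0\leq Q_{\mathbf f}\leq\ka(\mu_i)Q_{\mathbf f'}\quad\text{almost everywhere},$$
where $\ka(\mu_i)$ acts on each entry. Since $\|P_i^{-1}\|\leq2$, we also have $0\leq\overline Q_{\mathbf f'}\leq4\overline Q_{\mathbf f}$.

The Hilbert--Schmidt norm is monotone on positive matrices. Using (\ref{gap}) on each entry, we obtain
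$$\|Q_{\mathbf f}\|_2\leq\|\ka(\mu_i)Q_{\mathbf f'}\|_2\leq\|\overline Q_{\mathbf f'}\|_{\HS}+\tfrac18\|Q_{\mathbf f'}\|_2\leq4\Big(1+\frac{c_N}8\Big)\|\overline Q_{\mathbf f}\|_{\HS}.$$
So $c_N\leq4+c_N/2$, that is, $c_N\leq8$.\epr

\subsection{Constancy of inner products}

For $u\in V$ with $\|u\|_4<\infty$, define
$$T_u:E_2\to L^2_0(X),\qquad T_uw=[w,u]-\langle w|u\rangle.$$
This operator is bounded, by H\"older's inequality and Lemma \ref{L4}. As $E_2$ is $G_1$-invariant, we have
\begin{equation}\label{equiv}
T_{\Pi(g)u}=\ka_0(g)\,T_u\,\Pi(g^{-1})|_{E_2}\qquad(g\in G_1).
\end{equation}

\begin{Lem}\label{schatten}
The operator $T_uT_u^*$ is Hilbert--Schmidt, and $\|T_uT_u^*\|_{\HS}\leq8\|u\|_4^2$.
\end{Lem}

\bpr Let $L$ be a finite-dimensional subspace of $E_2$. Let $w_1,\dots,w_N$ be an orthonormal basis of $L$ which diagonalizes the compression of $T_u^*T_u$ to $L$. The eigenvalues are $t_j=\|T_uw_j\|_2^2$. Consider the family $\mathbf f=(\sqrt{t_j}\,w_j)_j$, for which $\overline Q_{\mathbf f}={\rm diag}(t_j)$.

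For vectors $y_1,\dots,y_N,z$ in a Hilbert space, $\sum_j|\langle y_j|z\rangle|^2$ is at most $\|z\|^2$ times the operator norm of the Gram matrix of the $y_j$. Applying this at each point of $X$, and then Proposition \ref{gram}, we get
\begin{align*}
\sum_jt_j^2\leq\int_X\sum_jt_j\,|[w_j,u]|^2\,dm&\leq\int_X\|Q_{\mathbf f}(x)\|_{\HS}\,|u|^2(x)\,dm(x)\\
&\leq8\Big(\sum_jt_j^2\Big)^{1/2}\|u\|_4^2.
\end{align*}
So every finite-dimensional compression of $T_u^*T_u$ has Hilbert--Schmidt norm at most $8\|u\|_4^2$. The same bound then holds for $T_u^*T_u$, and hence for $T_uT_u^*$.\epr

\begin{Prop}\label{key}
For $f\in E_1$ and $w\in E_2$, the function $[w,f]$ is constant almost everywhere on $X$.
\end{Prop}

\bpr Fix a bounded function $\varphi\in L^2_0(X)$. We must show that $\langle T_fw|\varphi\rangle=0$. For $k\geq1$, set $u=P_1^{-k}f\in E_1$. Proposition \ref{gram} and Lemma \ref{schatten} give
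$$\|T_uT_u^*\|_{\HS}\leq64\cdot4^k\|f\|^2.$$
We have $\langle T_fw|\varphi\rangle=\langle\overline\varphi w|f\rangle$ and $f=\int\Pi(g)u\,d\mu_1^{*k}(g)$. So, by (\ref{equiv}),
$$\langle T_fw|\varphi\rangle=\int_{G_1}\langle T_{\Pi(g)u}w|\varphi\rangle\,d\mu_1^{*k}(g)=\int_{G_1}\langle\Pi(g^{-1})w|T_u^*\ka_0(g^{-1})\varphi\rangle\,d\mu_1^{*k}(g).$$
Let $R$ be the rank one operator $\langle\,\cdot\,|\varphi\rangle\varphi$ on $L^2_0(X)$, and set
$$R_k=\int_{G_1}\ka_0(g^{-1})R\,\ka_0(g)\,d\mu_1^{*k}(g).$$
The representation $\ka_0$ is equivalent to its conjugate, so its action by conjugation on Hilbert--Schmidt operators is equivalent to $\ka_0\otimes\ka_0$. By Lemma \ref{stable}, $\|R_k\|_{\HS}\leq8^{-k}\|\varphi\|_2^2$. The Cauchy--Schwarz inequality now yields
\begin{align*}
|\langle T_fw|\varphi\rangle|^2&\leq\|w\|^2\int_{G_1}\|T_u^*\ka_0(g^{-1})\varphi\|^2\,d\mu_1^{*k}(g)\\
&=\|w\|^2\,{\rm Tr}(T_uT_u^*R_k)\ \leq\ 64\cdot2^{-k}\,\|w\|^2\|f\|^2\|\varphi\|_2^2.
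\end{align*}
Letting $k\to\infty$ ends the proof.\epr

Let $V^{G_i}$ be the space of $G_i$-fixed vectors in $V$. Define $V_0$ as the closed linear span of
$$\Pi(G)(E_1\cap E_2),\qquad V^{G_1},\qquad V^{G_2}.$$
It is $G$-invariant. The operators $P_1,P_2$ are commuting positive contractions, and $V_0^\perp$ is orthogonal to $E_1\cap E_2$. Hence
\begin{equation}\label{half}
0\leq P\leq\tfrac12\quad\text{on }V_0^\perp.
\end{equation}

\begin{Cor}\label{constant}
For all $f,f'\in V_0$, we have $[f,f']=\langle f|f'\rangle$ almost everywhere.
\end{Cor}

\bpr It suffices to check that the bracket is constant on spanning vectors. Let $f,f'\in E_1\cap E_2$ and $g_i,h_i\in G_i$. The function $[\Pi(g_1g_2)f,\Pi(h_1h_2)f']$ is a translate of
$$[\Pi(h_2^{-1}g_2)f,\ \Pi(g_1^{-1}h_1)f'].$$
Here the first vector is in $E_1$ and the second is in $E_2$, so Proposition \ref{key} applies.

Next, $V^{G_i}$ is $G$-invariant and contained in $E_i$. So Proposition \ref{key} also covers the brackets of $V^{G_i}$ with $\Pi(G)(E_1\cap E_2)$, and those of $V^{G_1}$ with $V^{G_2}$. Finally, the bracket of two vectors of $V^{G_i}$ is $G_i$-invariant, and $G_i$ is ergodic on $X$.\epr

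\section{A super-rigidity result}

\subsection{Unitary representations}

\begin{Thm}\label{unitary}
Let $\Ga$ be a lattice in $G=G_1\times G_2$ satisfying (SG). There is a finite set $F\subset\Ga$ with the following property. To every unitary representation $(\pi,\H)$ of $\Ga$ one can associate a closed invariant subspace $\H_G$, and a unitary representation $\pi_G$ of $G$ on $\H_G$ which agrees with $\pi$ on $\Ga$, in such a way that:
\begin{enumerate}
\item[i)] $\max_{\ga\in F}\|\pi(\ga)\xi-\xi\|\geq\frac12\|\xi\|$ for every $\xi\in\H_G^\perp$;
\item[ii)] if $\pi$ almost has invariant vectors, then so does $\pi_G$;
\item[iii)] every bounded operator intertwining $(\pi,\H)$ with $(\pi',\H')$ maps $\H_G$ into $\H'_G$ and intertwines $\pi_G$ with $\pi'_G$.
\end{enumerate}
\end{Thm}

\bpr The continuous maps in $V_0$ form a $G$-invariant subspace. It is dense, as one sees by convolving with functions in $C_c(G)$. For such a map $f$, Corollary \ref{constant} gives $\|f(g)\|=\|f\|$ for every $g\in G$. So $f\mapsto f(e)$ extends to a linear isometry $J:V_0\to\H$. Since $f(\ga^{-1})=\pi(\ga)f(e)$, we have $J\Pi(\ga)=\pi(\ga)J$ for $\ga\in\Ga$. Set
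$$\H_G=J(V_0),\qquad\pi_G(g)=J\,\Pi(g)\,J^{-1}.$$
Then $\pi_G$ agrees with $\pi$ on $\Ga$. For $f\in V_0$ we have
\begin{equation}\label{form}
f(g)=\pi_G(g^{-1})Jf\quad\text{for almost every }g\in G;
\end{equation}
this is clear when $f$ is continuous, and follows in general by density.

(i) Choose a finite set $F$ with $\nu(\Ga\setminus F)\leq\frac18$. Let $\xi\in\H_G^\perp$. The map $f_\xi$ takes its values in $\H_G^\perp$, so $f_\xi\in V_0^\perp$ by (\ref{form}). From (\ref{D}) and (\ref{half}) we get
$$\|\xi\|^2\leq D(\xi)\leq\max_{\ga\in F}\|\pi(\ga)\xi-\xi\|^2+\tfrac12\|\xi\|^2.$$

(ii) If $\xi_k$ are almost invariant unit vectors, then $D(\xi_k)\to0$, so $\|P\|=1$. By (\ref{half}), the positive operator $\pi_G(\mu)$ has norm $1$. We conclude with (\ref{energy}).

(iii) If $T$ intertwines $\pi$ with $\pi'$, then $f\mapsto T\circ f$ intertwines the induced representations. It therefore respects the spaces $E_i$, $V^{G_i}$ and $V_0$. Evaluating continuous maps at $e$ gives the claim.\epr

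\subsection{Growth of cocycles}

To induce affine actions from a lattice which is not co-compact, one needs an integrability property. Under (SG) it is automatic.

\begin{Prop}\label{growth}
For every unitary representation $\pi$ of $\Ga$ and every $b\in Z^1(\Ga,\pi)$, there is a constant $C_b$ such that $\|b(\ga)\|\leq C_b(1+\ell(\ga))$ for all $\ga\in\Ga$.
\end{Prop}

\bpr We first show that, for some constant $C$ independent of $\pi$,
\begin{equation}\label{poincare}
\|\pi(\ga)\xi-\xi\|^2\leq C(1+\ell(\ga))^2D(\xi)\qquad(\xi\in\H,\ \ga\in\Ga).
\end{equation}
Let $f$ be the orthogonal projection of $f_\xi$ on $V_0$, and let $\eta=Jf$. By (\ref{D}), (\ref{half}) and (\ref{form}),
$$\int_\Omega\|\xi-\pi_G(\omega^{-1})\eta\|^2d\omega=\|f_\xi-f\|^2\leq D(\xi),\qquad\langle(1-\pi_G(\mu))\eta|\eta\rangle\leq\tfrac12D(\xi).$$
Let $a>0$ be the measure of $\Omega\cap S$. Pick $\omega\in\Omega\cap S$ with $\|\xi-\pi_G(\omega^{-1})\eta\|^2\leq D(\xi)/a$. Then
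$$\|\pi(\ga)\xi-\xi\|\leq2\sqrt{D(\xi)/a}+\|\pi_G(\omega\ga\omega^{-1})\eta-\eta\|.$$
As $\ell(\omega\ga\omega^{-1})\leq\ell(\ga)+2$, inequality (\ref{poincare}) follows from (\ref{energy}).

Since $\nu$ has a finite second moment, there is a finite set $F'\subset\Ga$ such that $C\sum_{\ga\notin F'}\nu(\ga)(1+\ell(\ga))^2\leq\frac12$. Inserting (\ref{poincare}) in the definition of $D$ gives
$$D(\xi)\leq\max_{s\in F'}\|\pi(s)\xi-\xi\|^2+\tfrac12D(\xi).$$
Hence, in every unitary representation of $\Ga$,
\begin{equation}\label{finiteset}
\|\pi(\ga)\xi-\xi\|^2\leq2C(1+\ell(\ga))^2\max_{s\in F'}\|\pi(s)\xi-\xi\|^2.
\end{equation}
By Schoenberg's theorem \cite[Appendix C]{BHV}, for each $t>0$ there are a unitary representation $\pi_t$ and a unit vector $\xi_t$ with $\|\pi_t(\ga)\xi_t-\xi_t\|^2=2(1-e^{-t\|b(\ga)\|^2})$. Apply (\ref{finiteset}) to $\xi_t$, divide by $2t$, and let $t\to0$.\epr

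\subsection{Affine actions}

The next lemma is Shalom's argument for products \cite[Theorem 3.1]{Sha}, in the form that we need.

\begin{Lem}\label{shalom}
We have $H^1(G,\Pi|_{V_0^\perp})=0$.
\end{Lem}

\bpr Let $a$ be an affine isometric action of $G$ on $V_0^\perp$ with linear part $\Pi$. The affine maps $A_i=\int a(g)\,d\mu_i(g)$ commute, and have linear parts $P_i$. By (\ref{half}), $A_1A_2$ has a unique fixed point $u$, which is then fixed by $A_1$ and by $A_2$.

For $h\in G_2$, the point $a(h)u$ is also fixed by $A_1$. So the vector $a(h)u-u\in V_0^\perp$ is fixed by $P_1$, and hence by $G_1$. It is zero, because $V^{G_1}\subset V_0$. By symmetry, $u$ is fixed by $G_1$ as well.\epr

\begin{Thm}\label{affine}
Let $\Ga$ be a lattice in $G=G_1\times G_2$ satisfying (SG). Let $\alpha$ be an affine isometric action of $\Ga$ on $\H$, with linear part $\pi$. There exists $v\in\H$ such that $v+\H_G$ is $\alpha(\Ga)$-invariant, and such that the action on $v+\H_G$ extends to an affine isometric action of $G$ with linear part $\pi_G$. Moreover, the restriction map
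$$H^1(G,\pi_G)\longrightarrow H^1(\Ga,\pi)$$
is an isomorphism.
\end{Thm}

\bpr Let $b$ be the cocycle of $\alpha$. The map $\Phi_0(g)=b(c(g)^{-1})$ satisfies $\Phi_0(g\ga)=\alpha(\ga)^{-1}\Phi_0(g)$. Set
$$\widetilde b(h)(g)=\Phi_0(h^{-1}g)-\Phi_0(g)\qquad(g,h\in G).$$
By Proposition \ref{growth}, for $\omega\in\Omega$ we have
$$\|\widetilde b(h)(\omega)\|=\|b(c(h^{-1}\omega))\|\leq C_b(1+2\ell(h)+2\ell(\omega)).$$
So $\widetilde b(h)\in V$ by Lemma \ref{tails}. The map $\widetilde b$ is a measurable cocycle for $\Pi$, and is therefore continuous.

By Lemma \ref{shalom}, there is $u\in V_0^\perp$ such that the cocycle $B=\widetilde b+\partial_u$ takes its values in $V_0$. Set $\Phi=\Phi_0+u$ and $\beta=J\circ B\in Z^1(G,\pi_G)$. We still have $\Phi(g\ga)=\alpha(\ga)^{-1}\Phi(g)$. For every $h$ and almost every $g$, formula (\ref{form}) gives
$$\Phi(h^{-1}g)-\Phi(g)=B(h)(g)=\pi_G(g^{-1})\beta(h)=\beta(g^{-1}h)-\beta(g^{-1}).$$
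Thus $g\mapsto\Phi(g)-\beta(g^{-1})$ is invariant almost everywhere under each left translation. It is therefore almost everywhere equal to some vector $v$. The relation $\Phi(g\ga^{-1})=\alpha(\ga)\Phi(g)$ becomes
$$v+\beta(\ga)+\pi(\ga)\beta(g^{-1})=\alpha(\ga)v+\pi(\ga)\beta(g^{-1}).$$
Hence $\alpha(\ga)v=v+\beta(\ga)$ for all $\ga\in\Ga$, that is, $b+\partial_v=\beta|_\Ga$. The required extension is
$$g\cdot(v+\xi)=v+\pi_G(g)\xi+\beta(g)\qquad(\xi\in\H_G).$$
This also proves that the restriction map is onto.

For injectivity, let $a$ be an affine action of $G$ with linear part $\pi_G$, whose cocycle is a coboundary for $\pi$ on $\Ga$. Projecting to $\H_G$, we find a point $w$ fixed by $a(\Ga)$. The image of $m$ under $g\Ga\mapsto a(g)w$ is an $a(G)$-invariant probability measure. A ball of measure $>\frac12$ meets all its translates. So $a$ has bounded orbits, and hence a fixed point.\epr

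\begin{Cor}\label{irred}
Let $\Ga$ satisfy (SG), and let $\alpha$ be any affine isometric action of $\Ga$. The following are equivalent:
\begin{enumerate}
\item[i)] $\alpha$ is irreducible.
\item[ii)] $\alpha$ is the restriction of an irreducible affine isometric action of $G$.
\end{enumerate}
In this case $\H_G=\H$, and the extension can be chosen with linear part $\pi_G$.
\end{Cor}

\bpr $(i)\Rightarrow(ii)$ By irreducibility, the subspace $v+\H_G$ of Theorem \ref{affine} is all of $\H$. The extension is irreducible because its restriction is.

$(ii)\Rightarrow(i)$ A cocycle of $G$ grows at most linearly in $\ell$. So it is integrable on $\Omega$ by Lemma \ref{tails}, and (B2) applies.\epr

\section{Applications}

\subsection{Lattices in algebraic groups}\label{alg}

By a \emph{standard simple group} we mean a group $\mathbf G(K)^+$, where $K$ is a local field and $\mathbf G$ is a connected, adjoint, absolutely simple, isotropic $K$-group. Here $\mathbf G(K)^+$ is the subgroup generated by the $K$-points of the unipotent radicals of the parabolic $K$-subgroups. Examples are $PSL_2(\mathbf Q_p)$ and all connected non-compact simple Lie groups with trivial centre.

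Unless stated otherwise, in this section $G=G_1\times\dots\times G_n$ is a product of $n\geq2$ standard simple groups, and $\Ga$ is an irreducible lattice in $G$, that is, its projection to every proper sub-product is dense. We use three known facts.
\begin{enumerate}
\item[(F1)] Each $G_i$ is compactly generated and perfect. It is generated by elements $u$ for which there is $a\in G_i$ with $a^kua^{-k}\to e$ (see \cite[Chapter I]{Mar}).
\item[(F2)] $G$ has a compact subgroup $U$ such that the convolution algebra of compactly supported $U$-bi-invariant measures is commutative. One takes a product of maximal compact subgroups, special ones at the non-archimedean places (see \cite{Car} for the latter case).
\item[(F3)] For each $i$, the representation of $G_i$ on $L^2_0(G/\Ga)$ does not weakly contain the trivial representation. This is the strong spectral gap theorem. It rests on arithmeticity and on bounds towards the Ramanujan conjectures, in particular \cite{Clo}. See \cite{KS} for Lie groups and \cite[Section 5]{BGL} in general.
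\end{enumerate}

By (F1), \emph{a unitary representation $\sigma$ of $G_i$ or of $G$ which generates a finite von Neumann algebra is trivial}. Indeed, for a normal tracial state $\tau$, the function $\tau\circ\sigma$ is continuous and invariant under conjugation. So $\tau(\sigma(u))=1$ for $u$ as in (F1), and as $\tau$ is arbitrary, $\sigma(u)=1$. In particular, the $G_i$ have no non-trivial finite-dimensional unitary representation. Together with (F3), this shows that $\Ga$ satisfies (SG) in $G_1\times(G_2\times\dots\times G_n)$.

The following lemma adapts the classical proof that spherical representations have no cohomology; compare \cite{Del}.

\begin{Lem}\label{gelfand}
The linear part $\sigma$ of an irreducible affine isometric action of $G$ has no non-zero $U$-fixed vector. In particular, it does not weakly contain the trivial representation.
\end{Lem}

\bpr As $G$ is perfect, the cocycle has zero projection on the $G$-fixed vectors. So there are no such vectors, by (B1). Let $\lambda$ be a symmetric, compactly supported, $U$-bi-invariant probability measure whose support generates $G$. Then $1$ is not an eigenvalue of $\sigma(\lambda)$.

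Let $p$ be the projection onto the space $\H^U$ of $U$-fixed vectors, and suppose that $p\neq0$. For some $\delta\in(0,1)$, the spectral subspace $L_0$ of $\sigma(\lambda)|_{\H^U}$ for $[-1,1-\delta]$ is non-zero. By (F2), it is invariant under every $p\sigma(g)p$. So the closed span $L$ of $\sigma(G)L_0$ satisfies $pL=L_0$, and $1-\sigma(\lambda)$ is invertible on $L$.

Let $a$ be the projected action on $L$. The affine map $\int a(g)\,d\lambda(g)$ has a unique fixed point $v$, which is fixed by $U$. By (F2) and uniqueness, $v$ is also fixed by the average of $a$ over each double coset $UgU$. This means that the cocycle $b(g)=a(g)v-v$ satisfies $pb(g)=0$ for all $g$. Then
$$p\,\sigma(h)b(g)=p\,b(hg)-p\,b(h)=0\qquad(g,h\in G).$$
So $b(g)$ is orthogonal to $\sigma(G)L_0$, and hence $b=0$. This contradicts (B1).\epr

\begin{Thm}\label{superrig}
Let $\Ga$ be an irreducible lattice in a product $G=G_1\times\dots\times G_n$ of $n\geq2$ standard simple groups. For an arbitrary affine isometric action $\alpha$ of $\Ga$, the following are equivalent:
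\begin{enumerate}
\item[i)] $\alpha$ is irreducible.
\item[ii)] $\alpha$ is conjugate to $(\alpha_1\oplus\dots\oplus\alpha_n)|_\Ga$, where each $\alpha_i$ is an irreducible action of $G$ (possibly on the zero space) factoring through $G_i$.
\end{enumerate}
In this case the linear part of $\alpha$ does not weakly contain the trivial representation.
\end{Thm}

\bpr $(i)\Rightarrow(ii)$ By Corollary \ref{irred}, $\alpha$ extends to an irreducible action of $G$ with linear part $\pi_G$. By Lemma \ref{gelfand}, $\pi_G$ does not weakly contain the trivial representation. So (B4) gives (ii), and Theorem \ref{unitary}(ii) gives the last assertion.

$(ii)\Rightarrow(i)$ By Lemma \ref{gelfand} and (B4), the action $\bigoplus_i\alpha_i$ is irreducible. Apply Corollary \ref{irred}.\epr

\begin{Cor}\label{general}
Let $G$ be a finite product of groups $\mathbf G_i(K_i)$, with $\mathbf G_i$ connected, almost simple and isotropic over the local field $K_i$. Let $\Ga$ be a lattice in $G$ whose projection to each factor is dense. Then the linear part of an irreducible affine isometric action $\alpha$ of $\Ga$ never weakly contains the trivial representation. So \cite[Theorem 6.4]{BPV} applies to every such action.
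\end{Cor}

\bpr By the structure theory of lattices (\cite[Sections I.2.3, II.6, IX.3]{Mar} and \cite{Rag}), $\Ga$ is finitely generated. Moreover, it has a subgroup $\Ga'$ of finite index whose quotient $\Ga''$ by a finite central subgroup is a product of irreducible lattices in products of standard simple groups. Each of these products has at least two factors, because no projection of $\Ga$ to a factor is discrete.

Choose one simple factor in each product. Let $L_1$ be the product of the chosen factors, and $L_2$ the product of the others. By (F3), the lattice $\Ga''$ satisfies (SG) in $L_1\times L_2$.

By (B2), $\alpha|_{\Ga'}$ is irreducible. By (B3), it factors through $\Ga''$, since a translation of finite order is trivial. Corollary \ref{irred}, Lemma \ref{gelfand} and Theorem \ref{unitary}(ii) show that its linear part has no almost invariant vectors. The same is then true for $\alpha$.\epr

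We return to the standing assumptions of this section.

\begin{Cor}\label{WIE}
An irreducible unitary representation $\pi$ of $\Ga$ which almost has invariant vectors is trivial.
\end{Cor}

\bpr By Theorem \ref{unitary}(ii), we have $\H_G=\H$, and $\pi_G$ is irreducible and almost has invariant vectors. By (F2), the space $\H^U$ has dimension at most $1$. Almost invariant vectors are close to $\H^U$, so this space is a line of $G$-fixed vectors.\epr

\begin{Ex}\rm
It is shown in \cite[Example 6.6]{BPV} that, among the irreducible unitary representations of $PSL_2(\ZZ[\frac1p])$ which do not weakly contain the trivial one, exactly three have non-zero $H^1$. By Corollary \ref{WIE} and Corollary \ref{finite} below, there are no others in the whole unitary dual. This group is finitely generated, and is neither virtually nilpotent nor Kazhdan, so it also answers the question in \cite{Mrr} mentioned in the Introduction.
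\end{Ex}

\subsection{Finite von Neumann algebras}

Let $F\subset\Ga$ be the finite set given by Theorem \ref{unitary}.

\begin{Cor}\label{finite}
Let $(\pi,\H)$ be a unitary representation of $\Ga$ such that $\pi(\Ga)''$ is a finite von Neumann algebra. Then $\H_G$ is the space of $\Ga$-fixed vectors, and $\pi_G$ is trivial. Consequently $H^1(\Ga,\pi)=0$ and, if $\pi$ has no non-zero fixed vector,
$$\max_{\ga\in F}\|\pi(\ga)\xi-\xi\|\geq\tfrac12\|\xi\|\qquad(\xi\in\H).$$
In particular, the trivial representation is isolated among the finite-dimensional irreducible unitary representations of $\Ga$. That is, $\Ga$ has property (T;FD), and hence property $(\tau)$ with respect to all its subgroups of finite index.
\end{Cor}

\bpr Extend $\pi_G(g)$ by zero on $\H_G^\perp$. By Theorem \ref{unitary}(iii), these operators commute with $\pi(\Ga)'$, so they lie in $\pi(\Ga)''$. Thus $\pi_G$ generates a finite von Neumann algebra, and is trivial. By Theorem \ref{unitary}(i), there is no non-zero fixed vector in $\H_G^\perp$. The remaining assertions follow from Theorems \ref{unitary}(i) and \ref{affine}, as $G$ is perfect.\epr

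\begin{Cor}\label{char}
Every extremal character of $\Ga$ is either the Dirac function at the identity, or the normalized trace of a finite-dimensional irreducible unitary representation.
\end{Cor}

\bpr The lattice $\Ga$ is arithmetic and has trivial amenable radical. By \cite[Theorem A]{BBHP}, the GNS representation $\pi$ of any other extremal character generates an amenable finite factor $M$. Then $M$ has a hypertrace, so $\pi\otimes\overline\pi$ almost has invariant vectors \cite[Theorem 5.1]{Bek90}. This representation generates a finite von Neumann algebra. By Corollary \ref{finite}, it has a non-zero fixed vector. So $\pi$ has a finite-dimensional sub-representation, and the factor $M$ is finite-dimensional.\epr

\subsection{Permutation representations}

A group has \emph{property FW} if, whenever it acts on a set $Y$ and $A\subset Y$ is such that $\ga A\,\triangle\,A$ is finite for all $\ga$, the cardinalities of these sets are bounded. The use of connectedness in the next proof follows \cite{Cor}.

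\begin{Cor}\label{FW}
Assume that $G$ is a connected Lie group. For every countable $\Ga$-set $Y$, we have $H^1(\Ga,\ell^2(Y))=0$, and $\max_{\ga\in F}\|\ga\xi-\xi\|\geq\frac12\|\xi\|$ for every $\xi\in\ell^2(Y)$ orthogonal to the fixed vectors. In particular, $\Ga$ has property FW.
\end{Cor}

\bpr Let $\pi$ be the representation on $\H=\ell^2(Y)$. By Theorems \ref{unitary} and \ref{affine}, it is enough to show that $\pi_G$ is trivial. By Theorem \ref{unitary}(iii), we may assume that $Y=\Ga/\Lambda$. If $\Lambda$ is finite or has finite index, Corollary \ref{finite} applies. So assume that both $\Lambda$ and $Y$ are infinite.

Suppose that some $G_i$ fixes a non-zero vector $\xi\in\H_G$. Let $Y_0$ be the finite set on which $|\xi|$ is maximal. It is preserved by every $\ga$ for which $\|\pi(\ga)\xi-\xi\|$ is small enough, and hence by every $\ga$ whose image in $G/G_i$ is close enough to the identity. These elements generate $\Ga$, since $\Ga$ has dense image in the connected group $G/G_i$. So $Y_0$ is $\Ga$-invariant, which is absurd.

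By the Howe--Moore theorem \cite{HM}, the coefficients of $\pi_G$ therefore vanish at infinity. The projection of $\delta_\Lambda$ on $\H_G$ is fixed by the infinite discrete group $\Lambda$, so it is zero. As $\delta_\Lambda$ is cyclic, $\H_G=0$.

Property FW follows by considering the cocycle $\ga\mapsto1_{\ga A}-1_A$, which involves only countably many orbits.\epr

\section{Comparison with the amenable case}

For a general co-compact lattice with dense projections, Corollary \ref{irred} is false. So one needs an assumption either on the linear part, as in \cite{BPV}, or on the lattice.

Let $A\in SL_4(\ZZ)$ be the companion matrix of the irreducible polynomial $x^4-x^3-x^2-x+1$. Then $\RRR^4=W_1\oplus W_2$, where $W_1$ and $W_2$ are invariant planes, $A$ is hyperbolic on $W_1$, and $A$ is an irrational rotation on $W_2$. Set
$$G_1=W_1\rtimes_A\ZZ,\qquad G_2=W_2\rtimes SO(2),\qquad\Ga=\ZZ^4\rtimes_A\ZZ.$$
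The map $(z_1+z_2,k)\mapsto\big((z_1,k),(z_2,A^k|_{W_2})\big)$ embeds $\Ga$ as a co-compact lattice in $G=G_1\times G_2$. Since the polynomial is irreducible, no non-zero rational linear form vanishes on $W_1$ or on $W_2$. So $\ZZ^4$ projects densely to both planes, and $\Ga$ projects densely to both factors.

\begin{Prop}
This lattice $\Ga$ has an irreducible affine isometric action which does not extend to $G$.
\end{Prop}

\bpr The automorphism $A$ is ergodic on the dual torus of $\ZZ^4$. So almost every character $\chi$ of $\ZZ^4$ has a dense orbit. Also, almost no $\chi$ extends to a character of $\RRR^4$ which is trivial on $W_2$. Fix $\chi$ with a dense orbit and with no such extension, and let $\pi={\rm Ind}_{\ZZ^4}^\Ga\chi$, acting on $\ell^2(\ZZ)$.

The representation $\pi$ is irreducible, because the characters $A^k\chi$ are pairwise distinct. It almost has invariant vectors, because the orbit of $\chi$ stays near the trivial character for arbitrarily long intervals of time. By Example \ref{guichardet}, $\pi$ is the linear part of an irreducible affine action.

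Suppose that $\pi$ extends to a representation $\sigma$ of $G$. The spectral measure of the vector $\delta_0$ for $\sigma|_{\RRR^4}$ is carried by the countable set of characters of $\RRR^4$ extending $\chi$. So one of these characters has an eigenvector. It is non-trivial on $W_2$, so its orbit under $SO(2)$ is uncountable. We obtain uncountably many pairwise orthogonal eigenvectors in $\ell^2(\ZZ)$, a contradiction.\epr

\end{document}
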